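\documentclass[10pt]{article}
\usepackage[margin=0.8in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\sfH}{\mathsf{H}}
\newcommand{\sfD}{\mathsf{D}}
\newcommand{\sfK}{\mathsf{K}}
\newcommand{\sfR}{\mathsf{R}}
\newcommand{\KL}{\mathsf{KL}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{rmk}{Remark}

\begin{document}

\title{Radius-free comparison inequalities for Gaussian location mixtures:\\ the second moment method is always sharp up to $\sqrt2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
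\maketitle

\begin{abstract}
We compare the $\chi^2$-divergence with the Hellinger distance for arbitrary Gaussian location mixtures, with no assumption on the dimension, the supports or the tails. After the signal is divided by $\sqrt2$ and one mixing distribution is conditioned on a likely event, the $\chi^2$-divergence between two close mixtures is at most an absolute constant times their original squared Hellinger distance. The factor $\sqrt2$ is optimal. A companion inequality for R\'enyi divergences shows that the second moment lower bound determines the minimax detection threshold of \emph{every} testing problem in the Gaussian location model, within a factor $\sqrt2$. We also prove that every subcritical Gaussian multiplicative chaos has $\sigma$-finite energy for the kernel $\exp(K/2)$, that a large low-degree second moment yields a polynomial threshold test, and that the second moment method is sharp up to constants for goodness-of-fit testing with bounded likelihood ratios and for arbitrary planted subgraphs. The proofs treat Gaussian interpolation as a noise channel and bound negative moments of the reversed channel.
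\end{abstract}

\section{Introduction}
\label{sec:intro}

This paper compares divergences between Gaussian location mixtures whose mixing distributions are unrestricted. Write $\bbP_\theta:=\mathcal N(\theta,I_d)$ and $\gamma:=\bbP_0$. For a probability measure $\pi$ on $\bbR^d$ and a signal strength $t\ge0$, let
\[
  \bbP_{\pi,t}:=\int\bbP_{t\theta}\,\pi(\rd\theta),\qquad \bbP_\pi:=\bbP_{\pi,1}.
\]
We use the squared Hellinger distance $\sfH^2(p,q):=\int(\sqrt p-\sqrt q)^2$ and the R\'enyi divergences $\sfD_\alpha(p\|q):=\frac1{\alpha-1}\log\int p^\alpha q^{1-\alpha}$. Thus $\sfD_{1/2}=-2\log(1-\sfH^2/2)$, $\sfD_1=\KL$ and $\sfD_2=\log(1+\chi^2)$. Let $\pi_E$ be $\pi$ conditioned on a Borel set $E$, and define the \emph{conditional $\chi^2$-divergence}
\[
  \calX_t(\pi\|\eta):=\min\Big\{1,\ \inf_{E:\,\pi(E)>0}\big[\chi^2(\bbP_{\pi_E,t}\|\bbP_{\eta,t})+\pi(E^c)\big]\Big\}.
\]
The event $E$ involves the signal only, and not the noise.

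\begin{thm}
\label{thm:main}
For every $d$ and all probability measures $\pi,\eta$ on $\bbR^d$,
\begin{equation}
\label{eq:main}
  \frac1{800}\,\calX_{1/\sqrt2}(\pi\|\eta)\ \le\ \sfH^2(\bbP_\pi,\bbP_\eta)\ \le\ 3\,\calX_1(\pi\|\eta).
\end{equation}
Moreover, let $\rho:=\rd\bbP_\pi/\rd\bbP_\eta$, $\lambda>0$, $0<\varepsilon<1/2$ and $E:=\{\theta:\bbP_\theta(\rho>\lambda)\le\varepsilon\}$. Then $\pi(E^c)\le\bbP_\pi(\rho>\lambda)/\varepsilon$. If $\pi(E)>0$, then for every $\alpha>1$,
\begin{equation}
\label{eq:contig}
  \sfD_\alpha\big(\bbP_{\pi_E,1/\sqrt\alpha}\,\big\|\,\bbP_{\eta,1/\sqrt\alpha}\big)\le\log\frac{\lambda}{\pi(E)}+C(\alpha,\varepsilon),
\end{equation}
where $C(\alpha,\varepsilon)<\infty$ depends only on $\alpha$ and $\varepsilon$.
\end{thm}

Theorem \ref{thm:main} is a converse to the conditional second moment method. If two sequences of mixtures merge in total variation, then by \eqref{eq:main} the conditional $\chi^2$-divergence at strength $1/\sqrt2$ tends to zero. If $\bbP_{\pi_n}$ is only contiguous to $\bbP_{\eta_n}$, then $\rho_n$ is tight under $\bbP_{\pi_n}$. In that case \eqref{eq:contig} gives a bounded second moment at strength $1/\sqrt2$, after conditioning on events of probability as close to one as we wish.

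If we reweight the mixing distribution instead of conditioning it, we obtain inequalities with exact constants.

\begin{thm}
\label{thm:renyi}
Let $0<\beta\le1<\alpha$, and put $t:=\sqrt{\beta/\alpha}$ and $\kappa:=\beta(\alpha-1)/(\alpha-\beta)$. For all probability measures $\pi,\eta$ on $\bbR^d$, there is a probability measure $\pi'$ equivalent to $\pi$ such that
\begin{equation}
\label{eq:renyi}
  \sfD_\alpha(\bbP_{\pi',t}\|\bbP_{\eta,t})+\frac{\alpha}{\alpha-1}\,\sfD_\kappa(\pi\|\pi')\ \le\ \sfD_\beta(\bbP_\pi\|\bbP_\eta).
\end{equation}
If a group of orthogonal maps preserves $\pi$ and $\eta$ and acts transitively on the support of $\pi$, one can take $\pi'=\pi$.
\end{thm}

The main statistical consequence concerns testing. For arbitrary non-empty sets $S_0,S_1\subset\bbR^d$, define the minimax risk and the best second moment by
\[
  \sfR:=\inf_{0\le\psi\le1}\Big\{\sup_{\theta\in S_0}\bbE_\theta\psi+\sup_{\theta\in S_1}\bbE_\theta(1-\psi)\Big\},
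  \qquad
  \calE_t:=\inf_{\pi,\eta}\big\{1+\chi^2(\bbP_{\pi,t}\|\bbP_{\eta,t})\big\},
\]
where $\pi$ and $\eta$ range over finitely supported priors on $S_1$ and $S_0$, respectively. For signal detection, where $S_0=\{0\}$, the second quantity is an explicit energy:
\begin{equation}
\label{eq:energy}
  \calE_t=\inf_\pi\iint\exp\big(t^2\langle\theta,\theta'\rangle\big)\,\pi(\rd\theta)\,\pi(\rd\theta').
\end{equation}

\begin{thm}
\label{thm:testing}
For all $S_0,S_1$ and every $0<t<1/\sqrt2$,
\begin{equation}
\label{eq:testing}
  \max\Big\{\frac1{1+\calE_1},\ 1-\frac12\sqrt{\calE_1-1}\Big\}\ \le\ \sfR\ \le\ \calE_t^{-(1-2t^2)}.
\end{equation}
\end{thm}

The lower bound in \eqref{eq:testing} is the classical second moment bound. The upper bound shows that, up to a factor $\sqrt2$ in the signal, it is the only obstruction to testing. Along any sequence of problems, consistent testing is impossible if $\calE_1$ stays bounded, and it is possible if $\calE_t\to\infty$ for some fixed $t<1/\sqrt2$. When $S_1$ is an orbit of a compact group of orthogonal maps, convexity shows that \eqref{eq:energy} is the energy of the uniform prior. The detection threshold can then be read off, within $\sqrt2$, from the law of the overlap $\langle\theta,\theta'\rangle$ alone.

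\begin{rmk}[Sharpness]
\label{rmk:sharp}
The conditioning is necessary, and the rescaling factors are optimal.
\begin{itemize}
\item \emph{The factor $\sqrt2$.} Fix $t>1/\sqrt2$ and $c\in(t^{-2},2)$. Let $S_1=\{\sqrt{c\log d}\,e_i:1\le i\le d\}$, let $\pi$ be uniform on $S_1$, and let $\eta=\delta_0$. Under $\gamma$, the ratio $\rho$ is an average of $d$ independent variables of mean one. For $1<r<\min\{2,2/c\}$, the von Bahr--Esseen inequality gives
\[
  \bbE_0|\rho-1|^r\le C\,d^{\,(r-1)(cr/2-1)}\longrightarrow0\qquad(d\to\infty).
\]
Hence $\sfH^2(\bbP_\pi,\gamma)\to0$ and $\sfR\to1$. On the other hand, every prior $\pi'$ on $S_1$ satisfies $1+\chi^2(\bbP_{\pi',t}\|\gamma)\ge d^{\,ct^2-1}\to\infty$. So $1/\sqrt2$ cannot be increased in \eqref{eq:main}, and for $t>1/\sqrt2$ the divergence of $\calE_t$ does not imply that a non-trivial test exists.

\item \emph{The conditioning.} For $\pi=(1-\varepsilon)\delta_0+\varepsilon\delta_\theta$ we have $\sfH^2(\bbP_\pi,\gamma)\le2\varepsilon$, while $\chi^2(\bbP_{\pi,t}\|\gamma)=\varepsilon^2(e^{t^2\|\theta\|^2}-1)$ is unbounded in $\theta$ for every $t>0$.

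\item \emph{Theorem \ref{thm:renyi}.} If $\pi=\delta_\theta$ and $\eta=\delta_{\theta'}$, both sides of \eqref{eq:renyi} equal $\beta\|\theta-\theta'\|^2/2$. No larger $t$ is possible.
\end{itemize}
\end{rmk}

Jia, Polyanskiy and Wu \cite{JPW} proved comparison inequalities for mixing distributions on a ball of radius $M$, with constants depending on $M$ and $d$. They also showed that $\KL\lesssim\sfH^2$ can fail for subgaussian mixing distributions. Lee and Ma \cite{LM} removed the dependence on $d$ by differentiating along the path $t\mapsto\bbP_{\pi,t}$. They obtained $\chi^2\le(18e^{4M^2}-2)\sfH^2$ and showed that the order $e^{4M^2}$ is necessary. Related comparisons for total variation and for empirical Bayes regret appear in \cite{JG,CW}. In high-dimensional testing the radius usually diverges, and so do these constants. We work on the same path as \cite{LM} but compare two different points of it, which removes the radius altogether. For this reason our inequalities do not contain theirs, which keep the signal strength fixed.

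The second moment method is the standard source of lower bounds in signal detection \cite{IS,Baraud,ACHZ,ABDL}. Matching upper bounds have been obtained by designing a test for each class of alternatives. Gaps of $\sqrt2$ between the two bounds appeared for sparse PCA, clustering and submatrix localization in \cite{Banks}, and Perry, Wein and Bandeira \cite{PWB} closed gaps of this size in spiked models by conditioning on the noise as well. Theorem \ref{thm:testing} shows that $\sqrt2$ is the largest loss the method can ever incur. We know of no earlier result that bounds this loss by any constant for general alternatives.

Our analytic tools are Borell's reverse hypercontractivity \cite{Borell82} and noise stability \cite{Borell85} theorems. Liu, van Handel and Verd\'u \cite{LvHV} used reverse hypercontractivity to smooth tests in proofs of strong converses, and that is the closest precedent for our method that we know. It is also well known that forward hypercontractivity \cite{Nelson} bounds $\sfD_\alpha(\bbP_{\pi,t}\|\gamma)$ in terms of $\sfD_\beta(\bbP_\pi\|\gamma)$ when $t^2\le(\beta-1)/(\alpha-1)$. This requires $\beta>1$, so it cannot start from the Hellinger distance or the KL-divergence.

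Section \ref{sec:proof} proves Theorems \ref{thm:main}--\ref{thm:testing}. Sections \ref{sec:gmc}--\ref{sec:product} treat multiplicative chaos, low-degree tests and non-Gaussian models.

\section{Proofs of Theorems \ref{thm:main}--\ref{thm:testing}}
\label{sec:proof}

One can lower the signal strength by adding noise to the observation, without knowing the signal. We first bound the divergence after adding noise by negative moments of a conditional expectation. These moments are computed with the signal \emph{fixed}, so they involve a single Gaussian measure. This is why the geometry of the mixing distributions plays no role.

\subsection{Interpolation as a noise channel}
\label{subsec:channel}

The first step is not specific to Gaussian measures. Let $X\sim\bbP_\theta$, and generate $Y$ from $X$ by a Markov kernel $\sfK$ that does not depend on $\theta$. Let $\bbP_\pi=\int\bbP_\theta\,\pi(\rd\theta)$, and let $\bbQ$ be another law for $X$. Suppose that the output laws $\bbP_\theta\sfK$ and $\bbQ\sfK$ have densities $\bar p_\theta$ and $\bar q>0$ with respect to a common measure.

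\begin{lemma}[Transfer through a channel]
\label{lem:transfer}
Let $f\ge0$ satisfy $f\,\rd\bbP_\pi\le\rd\bbQ$, and suppose that $k_\theta(y):=\bbE_\theta[f(X)\mid Y=y]$ is almost surely positive. Then
\begin{equation}
\label{eq:domination}
  \int k_\theta\,\bar p_\theta\,\pi(\rd\theta)\le\bar q\qquad\text{almost everywhere}.
\end{equation}
Consequently, for every $\alpha>1$ and every weight $w\ge0$,
\begin{equation}
\label{eq:transfer}
  \int\Big\{\int w(\theta)\,\bar p_\theta\,\pi(\rd\theta)\Big\}^{\alpha}\bar q^{\,1-\alpha}
  \ \le\ \int w(\theta)^\alpha\,\bbE_\theta\big[k_\theta(Y)^{1-\alpha}\big]\,\pi(\rd\theta).
\end{equation}
\end{lemma}

\begin{proof}
The left side of \eqref{eq:domination} is the density of $(f\bbP_\pi)\sfK$, and $(f\bbP_\pi)\sfK\le\bbQ\sfK$. For each $y$, H\"older's inequality gives
\[
  \Big\{\int w\,\bar p_\theta\,\rd\pi\Big\}^\alpha\le\Big\{\int k_\theta\,\bar p_\theta\,\rd\pi\Big\}^{\alpha-1}\int w^\alpha k_\theta^{1-\alpha}\,\bar p_\theta\,\rd\pi .
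\]
Apply \eqref{eq:domination}, divide by $\bar q^{\,\alpha-1}$, and integrate over $y$.
\end{proof}

For the rest of this section, $0<t<1$, $\bbQ=\bbP_\eta$, and the channel is
\[
  Y=tX+\sqrt{1-t^2}\,Z,\qquad Z\sim\gamma\text{ independent of }X.
\]
Then $\bar p_\theta$ is the density of $\bbP_{t\theta}$ and $\bar q$ is the density of $\bbP_{\eta,t}$. We write $p$ and $q$ for the densities of $\bbP_\pi$ and $\bbP_\eta$. Let $U_tg(x):=\bbE\,g(tx+\sqrt{1-t^2}\,Z)$ be the Ornstein--Uhlenbeck operator. Given $\theta$, the vectors $X-\theta$ and $Y-t\theta$ are jointly Gaussian and standard, with correlation $t$. Therefore
\begin{equation}
\label{eq:reverse}
  k_\theta(Y)=U_t\big[f(\theta+\cdot)\big](Y-t\theta),\qquad Y-t\theta\sim\gamma .
\end{equation}

\paragraph{Negative moments.}
For a positive function $g$, put $\|g\|_s:=(\int g^s\,\rd\gamma)^{1/s}$ when $s\ne0$, and $\|g\|_0:=\exp\int\log g\,\rd\gamma$ when $\log g$ is integrable. Borell's reverse hypercontractive inequality \cite{Borell82} (see also \cite{MOS}) states that
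\begin{equation}
\label{eq:rhc}
  \|U_tg\|_r\ge\|g\|_s\qquad\text{whenever }r\le s<1\text{ and }t^2(1-r)\le1-s .
\end{equation}
This suffices for Theorem \ref{thm:renyi}. Theorem \ref{thm:main} needs the case $s=0$ for indicator functions, where \eqref{eq:rhc} gives nothing. The following substitute is proved in Appendix \ref{app:endpoint}.

\begin{lemma}[Endpoint bounds]
\label{lem:endpoint}
Let $A\subset\bbR^d$ be a Borel set.
\begin{enumerate}[label=(\roman*)]
\item If $\alpha>1$, $t=1/\sqrt\alpha$ and $\gamma(A^c)\le\varepsilon<1/2$, then $\int(U_t\one_A)^{1-\alpha}\,\rd\gamma\le C_0(\alpha,\varepsilon)<\infty$.
\item If $t=1/\sqrt2$ and $\gamma(A^c)\le1/4$, then $\displaystyle\int\frac{(1-U_t\one_A)^2}{U_t\one_A}\,\rd\gamma\le9\,\gamma(A^c)$.
\end{enumerate}
\end{lemma}

\subsection{Proof of the conditional comparison inequalities}

\paragraph{Proof of \eqref{eq:contig}.}
The bound on $\pi(E^c)$ is Markov's inequality. Let $G:=\{\rho\le\lambda\}$ and $t=1/\sqrt\alpha$. Apply Lemma \ref{lem:transfer} with $f=\one_G/\lambda$ and $w=\one_E$. For $\theta\in E$, the set $G-\theta$ has Gaussian measure at least $1-\varepsilon$. By \eqref{eq:reverse} and Lemma \ref{lem:endpoint}(i),
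\begin{equation}
\label{eq:unnormalized}
  \int\Big\{\int_E\bar p_\theta\,\pi(\rd\theta)\Big\}^\alpha\bar q^{\,1-\alpha}\le C_0(\alpha,\varepsilon)\,\lambda^{\alpha-1}\pi(E).
\end{equation}
Dividing by $\pi(E)^\alpha$ and taking logarithms proves \eqref{eq:contig}.

\paragraph{The upper bound in \eqref{eq:main}.}
For any $E$ with $\pi(E)>0$, data processing gives $\sfH^2(\bbP_\pi,\bbP_{\pi_E})\le\sfH^2(\pi,\pi_E)\le2\pi(E^c)$. By the triangle inequality and $\sfH^2\le\chi^2$,
\[
  \sfH^2(\bbP_\pi,\bbP_\eta)\le\Big\{\sqrt{2\pi(E^c)}+\sqrt{\chi^2(\bbP_{\pi_E}\|\bbP_\eta)}\Big\}^2\le3\big\{\pi(E^c)+\chi^2(\bbP_{\pi_E}\|\bbP_\eta)\big\}.
\]
Since also $\sfH^2\le2$, the upper bound follows.

\paragraph{The lower bound in \eqref{eq:main}.}
Let $t=1/\sqrt2$ and $\delta:=\sfH^2(\bbP_\pi,\bbP_\eta)$. We may assume $\delta\le1/800$. Define
\[
  G:=\{\rho\le4\},\qquad e(\theta):=\bbP_\theta(G^c),\qquad E:=\{\theta:e(\theta)\le1/4\}.
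\]
On $G^c$ we have $(\sqrt p-\sqrt q)^2\ge p/4$. Hence $\int e\,\rd\pi=\bbP_\pi(G^c)\le4\delta$, and
\begin{equation}
\label{eq:lostmass}
  \pi(E^c)+\int_Ee\,\rd\pi\le4\int e\,\rd\pi\le16\delta .
\end{equation}
Put $k_\theta(y):=\bbP_\theta(X\in G\mid Y=y)$, and split the unnormalized conditional mixture as
\[
  \int_E\bar p_\theta\,\rd\pi=a+b,\qquad a:=\int_Ek_\theta\,\bar p_\theta\,\rd\pi,\qquad b:=\int_E(1-k_\theta)\,\bar p_\theta\,\rd\pi .
\]
We estimate $b$ and $a-\bar q$ in the norm $\|v\|_*^2:=\int v^2/\bar q$.

By \eqref{eq:domination} with $f=\one_G/4$, we have $a\le4\bar q$. The Cauchy--Schwarz inequality gives $b^2\le a\int_E(1-k_\theta)^2k_\theta^{-1}\bar p_\theta\,\rd\pi$. Using \eqref{eq:reverse} and Lemma \ref{lem:endpoint}(ii), we obtain
\begin{equation}
\label{eq:b}
  \|b\|_*^2\le4\int_E\bbE_\theta\Big[\frac{(1-k_\theta(Y))^2}{k_\theta(Y)}\Big]\,\pi(\rd\theta)\le36\int e\,\rd\pi\le144\,\delta .
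\end{equation}

Next, let $a_1$ be the density of the measure $\int_E\bbP_\theta\,\pi(\rd\theta)$ restricted to $G$. The channel maps $a_1$ to $a$ and $q$ to $\bar q$. We have $a_1\le p$ and $a_1\le4q$. By \eqref{eq:lostmass}, $\int(\sqrt p-\sqrt{a_1})^2\le\int(p-a_1)\le16\delta$. Data processing (that is, Jensen's inequality) and the triangle inequality now give
\begin{equation}
\label{eq:a}
  \|a-\bar q\|_*^2\le\int\frac{(a_1-q)^2}{q}\le9\int(\sqrt{a_1}-\sqrt q)^2\le9\big(4\sqrt\delta+\sqrt\delta\big)^2=225\,\delta .
\end{equation}

The function $c\mapsto\|a+b-c\bar q\|_*$ is minimized at $c=\int(a+b)=\pi(E)$. By \eqref{eq:b} and \eqref{eq:a},
\[
  \pi(E)^2\,\chi^2(\bbP_{\pi_E,t}\|\bbP_{\eta,t})=\|a+b-\pi(E)\bar q\|_*^2\le(15+12)^2\delta=729\,\delta .
\]
Finally, $\pi(E)\ge1-16\delta\ge0.98$, so $\calX_t(\pi\|\eta)\le(729/0.98^2+16)\,\delta\le800\,\delta$. This completes the proof of Theorem \ref{thm:main}.

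\subsection{Proof of the R\'enyi comparison inequality}

Take $f:=q/p$ in Lemma \ref{lem:transfer}, and define
\[
  F(\theta):=\|f(\theta+\cdot)\|_{1-\beta},\qquad w:=F^{(\alpha-\beta)/\alpha},\qquad I:=\int p^\beta q^{1-\beta}\in(0,1].
\]
If $\beta<1$, Fubini's theorem gives $\int F^{1-\beta}\,\rd\pi=I$, so $0<F<\infty$ almost surely under $\pi$. If $\beta=1$, then $0<F<\infty$ because $|\log f|$ grows at most quadratically, and the identity $\int F^{1-\beta}\,\rd\pi=I$ is trivial.

Since $t^2\alpha=\beta$, inequality \eqref{eq:rhc} applies with $r=1-\alpha$ and $s=1-\beta$. Together with \eqref{eq:reverse}, it gives $\bbE_\theta[k_\theta(Y)^{1-\alpha}]\le F(\theta)^{1-\alpha}$. Thus \eqref{eq:transfer} becomes
\[
  \int\Big\{\int w\,\bar p_\theta\,\rd\pi\Big\}^\alpha\bar q^{\,1-\alpha}\le\int F^{\alpha-\beta}F^{1-\alpha}\,\rd\pi=I .
\]
By Jensen's inequality the left side is at least $W^\alpha$, where $W:=\int w\,\rd\pi$. So $0<W\le1$, and the probability measure $\pi':=w\pi/W$ satisfies
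\begin{equation}
\label{eq:step}
  \sfD_\alpha(\bbP_{\pi',t}\|\bbP_{\eta,t})+\frac\alpha{\alpha-1}\log W\le\frac{\log I}{\alpha-1}.
\end{equation}

Suppose that $\beta<1$. Then $1-\kappa=\alpha(1-\beta)/(\alpha-\beta)$, so $w^{1-\kappa}=F^{1-\beta}$ and $\sfD_\kappa(\pi\|\pi')=\log W-\frac{\log I}{1-\kappa}$. By \eqref{eq:step}, the left side of \eqref{eq:renyi} is at most
\[
  \frac{\log I}{\alpha-1}\Big(1-\frac{\alpha-\beta}{1-\beta}\Big)=\frac{\log I}{\beta-1}=\sfD_\beta(\bbP_\pi\|\bbP_\eta).
\]
Suppose that $\beta=1$, so that $\kappa=I=1$. We may assume that $\KL(\bbP_\pi\|\bbP_\eta)<\infty$. Then $\int\log F\,\rd\pi=-\KL(\bbP_\pi\|\bbP_\eta)$, and hence
\[
  \KL(\pi\|\pi')=\log W+\frac{\alpha-1}{\alpha}\,\KL(\bbP_\pi\|\bbP_\eta).
\]
Substituting this in \eqref{eq:step} gives \eqref{eq:renyi}.

Any orthogonal map that preserves $\pi$ and $\eta$ also preserves $f$, and therefore $F$. In the transitive case $w$ is thus constant on the support of $\pi$, and $\pi'=\pi$. This proves Theorem \ref{thm:renyi}.

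\subsection{Proof of the testing bounds}

The minimax theorem of Kraft and Le Cam \cite[Chapter 16]{LeCam} states that, for dominated families,
\begin{equation}
\label{eq:lecam}
  \sfR=\sup_{\pi,\eta}\int\min\{p,q\}.
\end{equation}
Here $\pi$ and $\eta$ range over finitely supported priors on the two hypotheses, and $p$ and $q$ are the mixture densities.

For any densities, $\int|p-q|\le\sqrt{\chi^2(p\|q)}$. Also, by the Cauchy--Schwarz inequality,
\begin{equation}
\label{eq:classical}
  \int\min\{p,q\}\ge\int\frac{pq}{p+q}\ge\Big\{\int\frac{p(p+q)}{q}\Big\}^{-1}=\frac1{2+\chi^2(p\|q)} .
\end{equation}
These two facts give the lower bound in \eqref{eq:testing}.

For the upper bound, fix $\pi$ and $\eta$, and apply Theorem \ref{thm:renyi} with $\alpha=2$ and $\beta=2t^2<1$. The prior $\pi'$ has the same finite support as $\pi$, so $\log\calE_t\le\sfD_\beta(p\|q)$. Hence
\[
  \int\min\{p,q\}\le\int p^\beta q^{1-\beta}=\exp\big\{-(1-\beta)\sfD_\beta(p\|q)\big\}\le\calE_t^{-(1-2t^2)} .
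\]
Theorem \ref{thm:testing} now follows from \eqref{eq:lecam}.

\section{Connections to Gaussian multiplicative chaos}
\label{sec:gmc}

Our constants depend on neither the dimension nor the radius, so the inequalities pass to signals of infinite norm. Let $(T,\mu)$ be a probability space, let $\theta_1,\theta_2,\ldots:T\to\bbR$ be measurable, and let $Z_1,Z_2,\ldots$ be independent standard Gaussian variables. Define
\[
  K_n(x,y):=\sum_{j\le n}\theta_j(x)\theta_j(y),\qquad
  M_{n,t}(E):=\int_E\exp\Big\{t\sum_{j\le n}\theta_j(x)Z_j-\frac{t^2}2K_n(x,x)\Big\}\mu(\rd x).
\]
The multiplicative chaos of the field $\sum_j\theta_jZ_j$ is called \emph{subcritical} if the martingale $M_{n,1}(T)$ is uniformly integrable \cite{Kahane,Shamov}.

The classical sufficient condition is that $T$ can be exhausted by sets on which the energies $\iint e^{K_n}\,\rd\mu\,\rd\mu$ stay bounded. The question of how subcriticality relates to the energy of the smaller kernel $e^{K/2}$, where $K$ is the covariance of the field, goes back to Kahane \cite{Kahane}; see also \cite{ST}. For arbitrary fields, the best necessary condition we know of is due to Shamov \cite{Shamov}: $K$ has finite polynomial moments after an equivalent change of $\mu$. We obtain the exponential moment, with the constant $1/2$.

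\begin{thm}
\label{thm:gmc}
If the chaos is subcritical, there are sets $E_1\subset E_2\subset\cdots$ with $\mu(\bigcup_mE_m)=1$ such that
\[
  \sup_n\bbE\big[M_{n,t}(E_m)^{1/t^2}\big]<\infty\qquad\text{for all }m\text{ and all }0<t<1 .
\]
In particular, if $K$ is an almost everywhere limit of a subsequence of $(K_n)$, then for every $m$,
\[
  \iint_{E_m\times E_m}e^{K(x,y)/2}\,\mu(\rd x)\,\mu(\rd y)<\infty .
\]
\end{thm}

\begin{proof}
Write $\theta(x):=(\theta_j(x))_{j\ge1}$ and $Z:=(Z_j)_{j\ge1}$. As in \cite{ST,Shamov}, consider the law $\bbP$ of the randomly shifted sequence $\theta(x)+Z$, where $x\sim\mu$ is independent of $Z$. Let $\rho_n$ be the density of $\bbP$ with respect to the law of $Z$ on the first $n$ coordinates. Then $\rho_n(Z)=M_{n,1}(T)$, so uniform integrability implies that $\bbP$ is absolutely continuous with respect to the law of $Z$. A non-negative martingale is almost surely bounded, and hence $\sup_n\rho_n<\infty$ almost surely under $\bbP$. By Fubini's theorem, the increasing sets
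\[
  E_m:=\Big\{x:\ \Pr\big[\sup_n\rho_n(\theta(x)+Z)>m\big]\le1/4\Big\}
\]
cover $T$ up to a null set.

Fix $n$, and let $\pi$ be the image of $\mu$ under $(\theta_1,\ldots,\theta_n)$. This map sends $E_m$ into the set $E$ of Theorem \ref{thm:main} for $\eta=\delta_0$, $\lambda=m$ and $\varepsilon=1/4$. With $\alpha=1/t^2$, inequality \eqref{eq:unnormalized} gives
\[
  \bbE\big[M_{n,t}(E_m)^\alpha\big]\le C_0(\alpha,1/4)\,m^{\alpha-1}.
\]
For $\alpha=2$, the left side equals $\iint_{E_m\times E_m}e^{K_n/2}\,\rd\mu\,\rd\mu$. Fatou's lemma gives the last claim.
\end{proof}

For a log-correlated field with critical parameter $t_c$, the chaos at strength $t<t_c$ has finite positive moments exactly for orders below $t_c^2/t^2$ \cite{RV}. Theorem \ref{thm:gmc} shows that, after localization, every Gaussian field has at least these moments.

\section{Connections to low-degree tests}
\label{sec:lowdegree}

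For $S\subset\bbR^d$ and $D\in\bbN$, the low-degree analogue of \eqref{eq:energy} is
\[
  \calE_t^{\le D}:=\inf_\pi\iint\sum_{j=0}^D\frac{t^{2j}\langle\theta,\theta'\rangle^j}{j!}\,\pi(\rd\theta)\,\pi(\rd\theta'),
\]
where $\pi$ ranges over finitely supported priors on $S$. The double integral is the squared norm of the projection of $\rd\bbP_{\pi,t}/\rd\gamma$ onto polynomials of degree at most $D$ in $L^2(\gamma)$. Its growth is widely used to predict whether efficient tests exist \cite{KWB}. A large norm does not by itself provide a test, because it gives no control of fluctuations under the alternative. In the Gaussian model, a factor $\sqrt2$ in the signal supplies that control.

\begin{thm}
\label{thm:lowdegree}
Let $0<t<1/\sqrt2$ and $\tau:=(\calE_t^{\le D})^{1-2t^2}$. There is a polynomial $V$ of degree at most $2D$ such that
\[
  \gamma(V>\tau)+\sup_{\theta\in S}\bbP_\theta(V\le\tau)\le2/\tau .
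\]
\end{thm}

\begin{proof}
Write $\calE:=\calE_t^{\le D}\ge1$. Let $\ell_\theta$ be the projection of $\rd\bbP_{t\theta}/\rd\gamma$ onto polynomials of degree at most $D$. Let $h_0$ be the point of least norm in the closed convex hull of $\{\ell_\theta:\theta\in S\}$. Then $\|h_0\|_{L^2(\gamma)}^2=\calE$, and $\langle h_0,\ell_\theta\rangle_{L^2(\gamma)}\ge\calE$ for all $\theta\in S$. Thus $h:=h_0/\sqrt\calE$ satisfies $\int h^2\,\rd\gamma=1$ and $\int h\,\rd\bbP_{t\theta}\ge\sqrt\calE$ for all $\theta\in S$.

Set $V:=U_t(h^2)$, a positive polynomial of degree at most $2D$. Since $\int V\,\rd\gamma=1$, Markov's inequality gives $\gamma(V>\tau)\le1/\tau$. Put $r:=1-1/(2t^2)<0$. For $\theta\in S$ we have $V(\theta+\cdot)=U_t[h^2(t\theta+\cdot)]$, so \eqref{eq:rhc} gives
\[
  \|V(\theta+\cdot)\|_r\ge\|h^2(t\theta+\cdot)\|_{1/2}=\Big(\int|h|\,\rd\bbP_{t\theta}\Big)^2\ge\calE .
\]
Markov's inequality for $V^r$ now gives $\bbP_\theta(V\le\tau)\le(\tau/\calE)^{-r}=1/\tau$.
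\end{proof}

If $S$ is an orbit of a compact group of orthogonal maps, uniqueness of $h_0$ shows that it is the low-degree likelihood ratio of the uniform prior. The test is then explicit: square this polynomial, apply $U_t$, and threshold.

\section{Connections to non-Gaussian testing problems}
\label{sec:product}

Lemma \ref{lem:transfer} applies to any channel. We use it here in two standard models. In each, the minimax risk is the smallest possible sum of the type I error and the worst-case type II error, and all priors are finitely supported.

\begin{thm}
\label{thm:product}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item \emph{Goodness of fit.} Let $Q$ be a probability measure, and let $\mathcal L$ be any non-empty family of probability densities $\ell\le B$ with respect to $Q$. Let $\sfR(n)$ be the minimax risk of testing $Q$ against $\{\ell Q:\ell\in\mathcal L\}$ from $n$ independent observations. Put $\calE(n):=\inf_\pi\iint(\int\ell\ell'\,\rd Q)^n\,\pi(\rd\ell)\,\pi(\rd\ell')$. Then
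\[
  \frac1{1+\calE(n)}\le\sfR(n)\le\calE(m)^{-1/2}\qquad\text{for every integer }0\le m\le\frac{n}{(1+\sqrt B)^2}.
\]
\item \emph{Planted sets.} Let $\mathcal S$ be any non-empty family of subsets of a finite set. Let $N$ contain each element independently with probability $u\in(0,1/4)$. Let $\sfR(u)$ be the minimax risk of testing the law of $N$ against the laws of $N\cup S$, $S\in\mathcal S$. Put $\calE(u):=\inf_\pi\iint u^{-|S\cap S'|}\,\pi(\rd S)\,\pi(\rd S')$. Then
\[
  \frac1{1+\calE(u)}\le\sfR(u)\le\calE(4u)^{-1/2}.
\]
\end{enumerate}
\end{thm}

Part (i) determines the sample complexity of every such goodness-of-fit problem, at constant risk, up to a factor $O(B)$. Part (ii) covers the detection of an arbitrary graph planted in an Erd\H{o}s--R\'enyi graph, a problem studied in \cite{EH}. It locates the critical edge probability within a factor $4$, and by symmetry the optimal prior is a uniformly random copy of the graph.

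\begin{proof}
Both lower bounds follow from \eqref{eq:lecam} and \eqref{eq:classical}. For the upper bounds, let $\bbQ$ be the null law, let $\theta$ index the alternatives, and fix a prior $\pi$. Let $p,q$ be densities of $\bbP_\pi,\bbQ$, and set $f:=q/p$ on $\{p>0\}$. We will choose a channel for which
\begin{equation}
\label{eq:star}
  \bbE\Big[\frac1{\bbE[f(X)\mid Y]}\Big]\le\big(\bbE\sqrt{f(X)}\big)^{-2}
\end{equation}
holds under each $\theta$ in the support of $\pi$.

Assume \eqref{eq:star} for now. Apply Lemma \ref{lem:transfer} with $\alpha=2$ and $w(\theta)=(\bbE_\theta\sqrt f)^2$. The right side of \eqref{eq:transfer} is at most $W:=\int w\,\rd\pi$, and $W\ge(\int\sqrt{pq})^2$ by Jensen's inequality. So $\pi':=w\pi/W$ satisfies
\begin{equation}
\label{eq:general}
  \int\min\{p,q\}\le\int\sqrt{pq}\le\sqrt W\le\big\{1+\chi^2(\bbP_{\pi'}\sfK\,\|\,\bbQ\sfK)\big\}^{-1/2}.
\end{equation}

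Inequality \eqref{eq:star} is a form of reverse hypercontractivity, and it tensorizes in the usual way (compare \cite{MOS}). Indeed, with $F=\sqrt f$ it is equivalent to
\[
  \bbE\big[F(X)^2G(Y)^2\big]\ge\big(\bbE F(X)\big)^2\big(\bbE G(Y)\big)^2\qquad\text{for all }G\ge0 .
\]
One direction is the Cauchy--Schwarz inequality. For the other, take $G=1/(\bbE[f(X)\mid Y]+\epsilon)$ and let $\epsilon\downarrow0$. The two-function form passes to independent pairs $(X_i,Y_i)$ by applying it to one coordinate at a time. This remains true if $F$ is restricted to coordinatewise decreasing functions, because sections and partial averages of such functions are decreasing. It therefore suffices to check \eqref{eq:star} for one coordinate and, by monotone convergence, for bounded $f$.

\emph{(i)} Let $t:=1/(1+\sqrt B)$. The channel keeps each observation with probability $t$ and otherwise replaces it by a fresh draw from $Q$. For one observation $X\sim\ell Q$, normalize $\bbE f(X)=1$ and put $s:=\bbE\sqrt{f(X)}$. Then $k:=\bbE[f(X)\mid Y=\cdot\,]=(t\ell f+1-t)/(t\ell+1-t)$, and $\bbE k(Y)=1$. By the Cauchy--Schwarz inequality,
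\[
  (\sqrt f+1)^2\le(t\ell f+1-t)\Big(\frac1{t\ell}+\frac1{1-t}\Big)\qquad\text{on }\{\ell>0\}.
\]
Consequently,
\[
  \bbE\frac1{k(Y)}-1=\bbE\frac{(k(Y)-1)^2}{k(Y)}=\int\frac{t^2\ell^2(f-1)^2}{t\ell f+1-t}\,\rd Q
  \le\int\ell\,(\sqrt f-1)^2\Big(t+\frac{t^2\ell}{1-t}\Big)\rd Q\le2-2s,
\]
where the last step uses $t^2B=(1-t)^2$. Since $3-2s\le s^{-2}$, this proves \eqref{eq:star}.

Put $c(\ell,\ell'):=\int(\ell-1)(\ell'-1)\,\rd Q$. The second moment in \eqref{eq:general} equals $\iint(1+t^2c)^n\,\rd\pi'\,\rd\pi'$. Each integral $\iint c^j\,\rd\pi'\,\rd\pi'$ is non-negative, because $c$ is a positive semidefinite kernel. Also $\binom mj\le t^{2j}\binom nj$ for $m\le t^2n$. Hence the second moment is at least $\iint(1+c)^m\,\rd\pi'\,\rd\pi'\ge\calE(m)$, and \eqref{eq:lecam} gives the claim.

\emph{(ii)} The channel adds each absent element independently with probability $3u/(1-u)$. It changes $u$ to $4u$ and leaves the planted set intact. The likelihood ratio $(p/q)(x)=\sum_S\pi(S)u^{-|S|}\one\{S\subset x\}$ is increasing in $x$. So $f$ is finite and decreasing on $\{x\supset S\}$ whenever $\pi(S)>0$.

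Under the alternative $S$, the coordinates in $S$ are deterministic. For any other coordinate, $X\le Y$ are Bernoulli variables with means $u$ and $4u$, and we may normalize $f(0)=1$ and $f(1)=s^2$ with $0\le s\le1$. Then $k(0)=1$ and $k(1)=(3+s^2)/4$. Since $2(1+s)\le3+s^2$,
\[
  \bbE\frac1{k(Y)}=1+\frac{4u(1-s^2)}{3+s^2}\le1+2u(1-s)\le\{1-u(1-s)\}^{-2}.
\]
This is \eqref{eq:star}. The second moment in \eqref{eq:general} equals $\iint(4u)^{-|S\cap S'|}\,\rd\pi'\,\rd\pi'\ge\calE(4u)$, and \eqref{eq:lecam} completes the proof.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:endpoint}}
\label{app:endpoint}

Let $\phi$ and $\Phi$ be the standard normal density and distribution function, and put $\bar\Phi:=1-\Phi$. Both claims are trivial when $\gamma(A)=1$. Otherwise write $\gamma(A)=\Phi(a)$ with $a>0$, and let $H:=\{x:x_1\le a\}$.

\subsection{Reduction to a half-space}

Borell's noise stability theorem \cite{Borell85} states that, for $0<t<1$ and every Borel set $A'$,
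\[
  \int_{A'}U_t\one_A\,\rd\gamma\le\int_{H'}U_t\one_H\,\rd\gamma,\qquad H':=\{x:x_1\le\Phi^{-1}(\gamma(A'))\}.
\]
Taking $A'=\{U_t\one_A>c\}$ gives, for every $c\in\bbR$,
\[
  \int(U_t\one_A-c)_+\,\rd\gamma\le\int_{H'}(U_t\one_H-c)\,\rd\gamma\le\int(U_t\one_H-c)_+\,\rd\gamma .
\]
The functions $U_t\one_A$ and $U_t\one_H$ have the same mean and take values in $(0,1)$. Every non-negative convex function $\Psi$ on $(0,1)$ is an increasing limit of non-negative piecewise linear convex functions. Each of these is an affine function plus a non-negative combination of functions $(\cdot-c)_+$. By monotone convergence,
\begin{equation}
\label{eq:convexorder}
  \int\Psi(U_t\one_A)\,\rd\gamma\le\int\Psi(U_t\one_H)\,\rd\gamma=\int_\bbR\Psi\bigg(\bar\Phi\Big(\frac{tz-a}{\sqrt{1-t^2}}\Big)\bigg)\phi(z)\,\rd z .
\end{equation}
We apply this to the convex functions $\Psi(k)=k^{1-\alpha}$ and $\Psi(k)=(1-k)^2/k$.

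\subsection{The one-dimensional integrals}

We use the standard Mills ratio bound
\begin{equation}
\label{eq:mills}
  \bar\Phi(s)\ge\frac{\phi(s)}{1+s},\qquad s\ge0 .
\end{equation}

\paragraph{Part (i).}
For $\Psi(k)=k^{1-\alpha}$, the right side of \eqref{eq:convexorder} decreases in $a$. It therefore suffices to show that it is finite at $a=\Phi^{-1}(1-\varepsilon)>0$. The range $z\le a/t$ contributes at most $2^{\alpha-1}$. For $z>a/t$, put $s:=(tz-a)/\sqrt{1-t^2}$. Since $\alpha-1=(1-t^2)/t^2$, we have $(\alpha-1)s^2=(z-a/t)^2$. By \eqref{eq:mills}, the integrand is at most
\[
  C_\alpha(1+s)^{\alpha-1}\exp\Big\{\frac{(z-a/t)^2-z^2}{2}\Big\}=C_\alpha(1+s)^{\alpha-1}\exp\Big\{\frac{a^2}{2t^2}-\frac{az}{t}\Big\}.
\]
The quadratic terms cancel exactly, and the result is integrable because $a>0$.

\paragraph{Part (ii).}
Now $t=1/\sqrt2$, so $U_t\one_H(x)=k(x_1)$ with $k(z):=\bar\Phi(z-\sqrt2a)$. The assumption $\bar\Phi(a)\le1/4$ implies $a\ge2/3$.

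For $z\le\sqrt2a$ we have $k\ge1/2$, and hence $(1-k)^2/k\le1-k$. This range contributes at most $\int(1-k)\phi=\bar\Phi(a)$ to the right side of \eqref{eq:convexorder}. By \eqref{eq:mills}, the remaining range contributes at most
\[
  \int_0^\infty\frac{\phi(\sqrt2a+s)}{\bar\Phi(s)}\,\rd s\le e^{-a^2}\int_0^\infty(1+s)\,e^{-\sqrt2as}\,\rd s=e^{-a^2}\Big(\frac1{\sqrt2a}+\frac1{2a^2}\Big).
\]
Using \eqref{eq:mills} once more, the ratio of this quantity to $\bar\Phi(a)$ is at most
\[
  \sqrt{2\pi}\,e^{-a^2/2}\Big(\frac{1+a}{\sqrt2a}+\frac{1+a}{2a^2}\Big).
\]
This expression decreases in $a$ and is less than $8$ at $a=2/3$. The total is therefore at most $9\bar\Phi(a)=9\gamma(A^c)$, which proves the lemma.

\end{document}
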